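\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]

\newcommand{\girth}{\mathit{girth}}
\newcommand{\rank}{\mathit{rank}}
\newcommand{\prune}{\mbox{\sc prune}}

\title{A Simple Linear-Time Algorithm for the Girth of a Planar Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{girth} of a graph is the least weight of a cycle in it.
Chang and Lu showed that the girth of an $n$-node unweighted
undirected planar graph can be found in $O(n)$ time. Their proof
combines a minimum-cut algorithm, a separator decomposition, a dynamic
distance oracle, and table lookup. We give a short proof that needs
none of these. The algorithm splits the graph into clusters of
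constant size, prunes each cluster by exhaustive search, and repeats
on a graph of half the size. It is deterministic and also handles
arbitrary nonnegative weights, for which the best deterministic bound
known to us was $O(n\log\log n)$.
\end{abstract}

\section{Introduction}

Let $G$ be an undirected graph with nonnegative edge weights. The
\emph{girth} of $G$, written $\girth(G)$, is the least total weight of
a cycle of $G$, or $\infty$ if $G$ is a forest. The graph is
\emph{unweighted} if all weights equal one. For unweighted $n$-node
planar graphs, the time needed to compute the girth was brought down
to $O(n^{5/4}\log n)$ by Djidjev~\cite{Djidjev}, to $O(n\log^2 n)$ by
Chalermsook, Fakcharoenphol, and Nanongkai~\cite{CFN}, to $O(n\log n)$
by Weimann and Yuster~\cite{WY}, and finally to $O(n)$ by Chang and
Lu~\cite{CL}. The linear-time algorithm calls the algorithm
of~\cite{CFN}, Goodrich's separator decomposition~\cite{Goodrich}, and
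Klein's dynamic distance oracle~\cite{Klein}. It reduces the problem,
through two levels of dynamic programming, to graphs small enough for
table lookup.

We give an elementary proof of the theorem of Chang and Lu. The only
outside algorithm it calls is linear-time planar embedding. The proof
never needs the weights to be one, so we state the theorem with
weights.

\begin{theorem}
\label{thm:main}
There is a deterministic $O(n)$-time algorithm that computes the girth
of any $n$-node simple undirected planar graph with nonnegative edge
weights.
\end{theorem}

Adding or comparing two weights takes constant time. If the input is
unweighted, all weights that arise are integers of value $O(n)$, so
the unweighted case makes no assumption about real arithmetic.

\medskip
\emph{Related work.}
For weighted planar graphs, the $O(n\log^2 n)$ bound of~\cite{CFN} was
improved to $O(n\log n\log\log n)$ by Italiano et al.~\cite{INSW} and
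to $O(n\log\log n)$ by \L\k{a}cki and Sankowski~\cite{LS}. By planar
duality, minimum-cut algorithms for general weighted graphs also
apply. Gholami and Hajiaghayi~\cite{GH} recently gave Monte Carlo
minimum-cut algorithms with constant error probability. One version of
their preprint states an $O((m+n)2^{O(\log^* n)})$ bound for $m$
edges, and another announces linear time. Their method, based on cuts
that cross a sampled tree at most twice, is considerably more involved
than ours.

Several of our ingredients are borrowed. Replacing each piece of a
planar graph by a small substitute is the theme of separator-based
sparsification~\cite{EGIS}. Keeping the shortest paths between
terminals and suppressing degree-two nodes is the basic construction
of distance-preserving minors, for which Krauthgamer, Nguy$\tilde{\hat{\mbox{e}}}$n, and
Zondiner~\cite{KNZ} showed that $k$ terminals in a planar graph may
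require $\Omega(k^2)$ nodes. The degree reductions of
Lemma~\ref{lem:degree} are standard and appear in~\cite{CFN,WY,CL}.
Lemma~\ref{lem:partition} is the star-contraction method of Czygrinow,
Ha\'n\'ckowiak, and Wawrzyniak~\cite{CHW}. Lemma~\ref{lem:crossing}
adapts the sampling proof of the crossing lemma due to Chazelle,
Sharir, and Welzl (see~\cite{AZ}). What we believe to be new is
Lemma~\ref{lem:rank} and its use in computing the girth.

\medskip
\emph{Overview.}
We make the graph cubic and split it into clusters of constant size
with few edges between them. The endpoints of these edges are the
terminals. We compute the girth of each cluster by exhaustive search.
A minimum-weight cycle that beats all these girths passes through each
cluster along shortest paths between terminals, and each such path
weighs \emph{less than the girth of the cluster}. So we may delete
every edge of a cluster that lies on no such path. The key fact is
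that, in a cluster with $k$ terminals, the remaining edges form only
$O(k)$ faces. Hence few faces remain in the whole graph, and
suppressing the degree-two nodes leaves a graph of at most half the
size.

Section~\ref{sec:prelim} fixes notation and derives
Theorem~\ref{thm:main} from a main lemma. Section~\ref{sec:framework}
describes the pruning and splits the main lemma into two tasks, which
are carried out in Sections~\ref{sec:task1} and~\ref{sec:task2}.
Section~\ref{sec:conclude} has closing remarks.

\section{Preliminaries}
\label{sec:prelim}

Unless called simple, a graph may have loops and parallel edges, which
form cycles with one and two edges. Paths and cycles do not repeat
nodes. We write $w(G)$ for the total edge weight of $G$, $|G|$ for its
number of nodes and edges, and $G[X]$ for the subgraph induced by a
node set $X$. A graph is \emph{cubic} if every node has degree three.
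Recall that minors of planar graphs are planar and that, by Euler's
formula, a simple planar graph with $k\ge1$ nodes has fewer than $3k$
edges.

\subsection{Rank and cheapest paths}

The \emph{rank} of a graph $G$ with $c$ connected components is
$\rank(G)=|E(G)|-|V(G)|+c$. This is the number of edges outside any
spanning forest of $G$. For a plane graph it is also the number of
bounded faces.

\begin{lemma}
\label{lem:euler}
If $G$ is planar and $\girth(G)\ge g$ for a real $g>0$, then
$\rank(G)\le 2w(G)/g$.
\end{lemma}
\begin{proof}
The boundary of each bounded face contains a cycle, so it has weight
at least $g$. Each edge borders at most two faces.
\end{proof}

To break ties, number the edges of the current graph $1,2,\ldots$ and
give edge $i$ the \emph{cost} $(w_i,2^i)$, where $w_i$ is its weight.
Costs are added coordinatewise and compared lexicographically, and
subgraphs inherit them. Every edge has positive cost, and distinct edge
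sets have distinct costs. Thus any two connected nodes are joined by a
unique \emph{cheapest} path, subpaths of cheapest paths are cheapest,
and the cheapest cycle has minimum weight. The powers of two need not
be computed: of two edge sets of equal weight, the costlier one
contains the highest-numbered edge of their symmetric difference.

\subsection{Reduction to cubic graphs}

\begin{lemma}
\label{lem:degree}
Let $G$ be a planar graph. Each of the following can be computed in
$O(|G|)$ time.
\begin{enumerate}
\item A planar graph of size $O(|G|)$ with maximum degree at most
  three and the same girth as $G$.
\item If $G$ has maximum degree at most three: a value
  $g\in[0,\infty]$ and a cubic planar graph $G^*$, possibly empty,
  with $\girth(G)=\min\{g,\girth(G^*)\}$ and
  $|V(G^*)|\le 2\,\rank(G)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Embed $G$ in the plane in linear time~\cite{BM}. Replace each node
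of degree $d\ge4$ by a zero-weight path with $d$ nodes, and attach the
$d$ incident edges to these nodes in their cyclic order. Every cycle
of $G$ extends to a cycle of the same weight in the new graph.
Conversely, the old edges of a cycle of the new graph form a nonempty
closed trail of $G$, which contains a cycle of no larger weight.

(2) Apply the following constant-time rules until none applies. Delete
a loop and record its weight. Delete a node of degree at most one.
Replace a loopless node of degree two and its two edges by a single
edge of the same total weight. Let $G^*$ be the resulting cubic graph,
and let $g$ be the least recorded weight, or $\infty$ if there is
none. The last two rules preserve the girth, so
$\girth(G)=\min\{g,\girth(G^*)\}$. No rule increases the rank, so
$\rank(G)\ge\rank(G^*)\ge|E(G^*)|-|V(G^*)|=|V(G^*)|/2$.
\end{proof}

\subsection{Deriving the theorem from the main lemma}

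\begin{lemma}
\label{lem:main}
Given an $n$-node cubic planar graph $G$, one can compute in $O(n)$
time a value $g\in[0,\infty]$ and a subgraph $G'$ of $G$ such that
$\girth(G)=\min\{g,\girth(G')\}$ and $\rank(G')\le n/4$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The two parts of Lemma~\ref{lem:degree} turn the input into a cubic
planar graph with $O(n)$ nodes. While the current graph is nonempty,
apply Lemma~\ref{lem:main} and then Lemma~\ref{lem:degree}(2). Each
such round takes time linear in the current number of nodes and at
least halves that number, so the total time is $O(n)$. The girth of
the input is the least of the values $g$ produced along the way.
\end{proof}

It remains to prove Lemma~\ref{lem:main}.

\section{Framework: clusters, terminals, and short paths}
\label{sec:framework}

\begin{definition}
{\rm Let $R$ be a graph and $K\subseteq V(R)$. A path is \emph{short}
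for $(R,K)$ if it is the cheapest path of $R$ between two distinct
nodes of $K$ and its weight is strictly less than $\girth(R)$. Let
$\prune(R,K)$ be obtained from $R$ by deleting every edge that lies on
no short path.}
\end{definition}

For example, let $R$ be a large unweighted square grid and let $K$ be
its outer nodes. Every row and column is the unique shortest path
between its ends, so no edge can be deleted without changing a
distance between nodes of $K$. But short paths have at most three
edges, so $\prune(R,K)$ keeps only edges near the outer face.

Suppose that $V(G)$ is partitioned into \emph{clusters}. An edge is
\emph{external} if its ends lie in different clusters. For a cluster
$X$, let $K_X$ be its set of \emph{terminals}, the nodes of $X$
incident to external edges. Define
\begin{equation}
\label{eq:def}
g=\min_X\girth(G[X]),\qquad
G'=\{\text{external edges}\}\cup\bigcup_X\prune(G[X],K_X).
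\end{equation}
We prove Lemma~\ref{lem:main} for this $g$ and $G'$ by completing two
tasks.
\begin{itemize}
\item \emph{Task 1.} Finding clusters of constant size with few
  external edges.
\item \emph{Task 2.} Showing that $\prune(G[X],K_X)$ has rank
  $O(|K_X|)$.
\end{itemize}
The pruning is correct for any choice of clusters.

\begin{lemma}
\label{lem:correct}
The value $g$ and the graph $G'$ of~\eqref{eq:def} satisfy
$\girth(G)=\min\{g,\girth(G')\}$.
\end{lemma}
\begin{proof}
Since $G'$ and all $G[X]$ are subgraphs of $G$, we have
$\girth(G)\le\min\{g,\girth(G')\}$. So it suffices to show that if
$\girth(G)<g$, then the cheapest cycle $C$ of $G$ lies in $G'$.

Since $w(C)<g$, the cycle $C$ lies in no single cluster, so it has an
external edge $e$. Removing all external edges from $C$ leaves a
collection of paths. Let $A$ be one of them with at least one edge. It
lies in some $G[X]$, has both ends in $K_X$, and satisfies
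$w(A)\le w(C)<\girth(G[X])$. Suppose that $G[X]$ had a cheaper path
between the ends of $A$. Substituting it for $A$ would give a closed
walk that is cheaper than $C$ and traverses $e$ exactly once. Such a
walk contains a cycle, contradicting the choice of $C$. Hence $A$ is
short for $(G[X],K_X)$, and $A$ lies in $G'$.
\end{proof}

\section{Task 1: computing the clusters}
\label{sec:task1}

\begin{lemma}
\label{lem:partition}
The nodes of an $n$-node cubic planar graph $G$ can be partitioned in
$O(n)$ time into clusters of $O(1)$ nodes with at most $n/10^5$
external edges.
\end{lemma}
\begin{proof}
Start with singleton clusters and merge them in phases, keeping each
cluster connected. In a phase, let $Q$ be the simple graph on the
clusters in which two clusters are adjacent if an edge of $G$ joins
them. It is a minor of $G$, so every nonempty subgraph of $Q$ has a
node of degree at most five. By repeatedly removing such a node, order
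the nodes of $Q$ so that each has at most five later neighbors.

For $i=1,\ldots,5$, form a rooted forest in which the parent of a node
is its $i$-th later neighbor, if there is one. Split the edges of each
forest into two sets according to the parity of the depth of the
parent. This partitions $E(Q)$ into ten sets, each forming
node-disjoint stars. Every external edge of $G$ corresponds to an edge
of $Q$, so one of the ten sets accounts for at least a tenth of the
external edges. Merge the clusters of each star in that set.

A phase takes $O(n)$ time and multiplies the number of external edges
by at most $0.9$. If every cluster has at most $s$ nodes before the
phase, then it has at most $3s$ neighbors in $Q$, so every new cluster
has at most $s+3s^2$ nodes. After $114$ phases the clusters therefore
still have $O(1)$ nodes, and at most $0.9^{114}\cdot 3n/2\le n/10^5$
edges are external.
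\end{proof}

\section{Task 2: bounding the rank of a pruned cluster}
\label{sec:task2}

The goal of this section is the following lemma. The random choices
and auxiliary objects in its proof are not part of the algorithm.

\begin{lemma}
\label{lem:rank}
If $R$ is a planar graph and $K\subseteq V(R)$, then
$\rank(\prune(R,K))\le 12000\,|K|$.
\end{lemma}

In a family of paths, an edge is \emph{private} to a path if it lies
on that path and on no other. Two paths \emph{cross} if they have a
common node but no common end. Section~\ref{sec:crossing} shows that
many paths with few ends must cross often. Section~\ref{sec:short}
shows that short paths can be trimmed so that they seldom cross.

\subsection{A crossing inequality for cheapest paths}
\label{sec:crossing}

\begin{lemma}
\label{lem:crossing}
Let $R$ be a planar graph and $U\subseteq V(R)$. Consider a family of
$m$ cheapest paths of $R$, each of which has a private edge and meets
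$U$ exactly in its two ends. If at most $\chi$ pairs of these paths
cross, then $p^2m-p^4\chi\le 3p\,|U|$ for every $0<p\le1$.
\end{lemma}
\begin{proof}
Fix a private edge $e_P$ of each path $P$. Deleting $e_P$ splits $P$
into two disjoint \emph{halves}; the one containing the end $u$ is the
\emph{$u$-half}. We first observe:
\begin{quote}
$(*)$\quad If distinct paths $P$ and $Q$ have a common end $z$, then
every common node $y$ lies in the $z$-half of both.
\end{quote}
Indeed, the subpaths of $P$ and $Q$ from $z$ to $y$ are both cheapest.
So they coincide, and they contain neither $e_P$ nor $e_Q$. By $(*)$,
no two paths have the same pair of ends.

Choose each node of $U$ independently with probability $p$, and keep
the paths whose two ends are chosen. For each crossing pair of kept
paths, discard one of the two. A crossing pair has four distinct ends,
so the expected number of surviving paths is at least $p^2m-p^4\chi$.

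For each chosen node $u$, let $B_u$ be the union of $u$ and the
$u$-halves of the surviving paths that end at $u$. It is connected and
meets $U$ only in $u$. We claim that the $B_u$ are pairwise disjoint.
Suppose that $y$ lies in $B_u$ and $B_v$ with $u\ne v$. Then
$y\notin U$, so $y$ lies in the $u$-half of a surviving path $P$ and
in the $v$-half of a surviving path $Q$. The halves of one path are
disjoint, so $P\ne Q$. Surviving paths do not cross, so $P$ and $Q$
have a common end $z$. Now $(*)$ gives $u=z=v$, a contradiction.

Contracting each $B_u$ and keeping the edges $e_P$ of the surviving
paths thus yields a simple minor of $R$, with one node per chosen node
and one edge per surviving path. So the number of surviving paths is
at most three times the number of chosen nodes. Taking expectations
proves the lemma.
\end{proof}

\subsection{Trimming the short paths}
\label{sec:short}

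\begin{proof}[Proof of Lemma~\ref{lem:rank}]
Let $H=\prune(R,K)$ and $g=\girth(R)$. If $g=0$, no path is short. If
$g=\infty$, then $R$ is a forest. In both cases $\rank(H)=0$, so assume
$0<g<\infty$. Let $\mathcal P$ be an inclusion-minimal family of short
paths that covers $E(H)$, and let $m=|\mathcal P|$. By minimality, each
$P\in\mathcal P$ has a private edge $e_P$. We show that
$\rank(H)\le2m$ and that $m\le6000\,|K|$.

\medskip
\emph{Step 1: A spanning forest that the paths seldom leave.}
Let $\lambda(e)\ge1$ be the number of paths of $\mathcal P$ that
contain the edge $e$ of $H$. Build a spanning forest $T$ of $H$ by
scanning the edges in nonincreasing order of $\lambda$ and taking each
edge that closes no cycle. For each integer $t\ge1$, let $H_t$ be the
subgraph formed by the edges with $\lambda(e)\ge t$. These edges are
scanned first, so exactly $\rank(H_t)$ of them lie outside $T$. By
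Lemma~\ref{lem:euler},
\begin{equation}
\label{eq:load}
\sum_{e\in E(H)\setminus E(T)}\lambda(e)
=\sum_{t\ge1}\rank(H_t)
\le\frac2g\sum_{t\ge1}w(H_t)
=\frac2g\sum_{P\in\mathcal P}w(P)
\le 2m.
\end{equation}
The last inequality holds because short paths weigh less than $g$.
Since $\lambda\ge1$, we get $\rank(H)\le2m$.

\medskip
\emph{Step 2: Cutting the forest.}
For each $P\in\mathcal P$ and each edge $e$ of $P$ that equals $e_P$
or lies outside $T$, put a \emph{token} labeled $P$ on each end of
$e$. By~\eqref{eq:load}, there are at most $2(m+2m)=6m$ tokens. Let
$b=10^5$, and root each tree of $T$. As long as some node has more
than $b$ tokens in its current subtree, take a lowest such node, add
it to a set $Z$, and detach its subtree. Each addition detaches more
than $b$ tokens, so $|Z|\le6m/b$. Every component of $T-Z$ holds at
most $b$ tokens.

\medskip
\emph{Step 3: Counting crossings.}
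Let $U=K\cup Z$. For each $P\in\mathcal P$, let $P^*$ be the minimal
subpath of $P$ that contains $e_P$ and has both ends in $U$. The $m$
paths $P^*$ are cheapest, have private edges, and meet $U$ exactly in
their ends.

Suppose that $P^*$ and $Q^*$ cross, and let $y$ be a common node. Then
$y\notin U$, since otherwise $y$ would be a common end. Walk along
$P^*$ from $y$ toward $e_P$, stopping just before the first edge that
equals $e_P$ or lies outside $T$. The walk uses only edges of $T$. It
visits only inner nodes of $P^*$, so it avoids $Z$. Its last node
carries a token labeled $P$. Hence the component of $T-Z$ containing
$y$ holds a token labeled $P$ and, by symmetry, a token labeled $Q$.
Each token shares a component with fewer than $b$ others, so at most
$6m\cdot b/2=3bm$ pairs of trimmed paths cross.

\medskip
\emph{Step 4: Applying the crossing inequality.}
Lemma~\ref{lem:crossing} gives $p^2m-3bp^4m\le3p\,(|K|+6m/b)$, that is,
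\[
\Bigl(p-3bp^3-\frac{18}{b}\Bigr)\,m\le3\,|K|.
\]
For $p=10^{-3}$, the coefficient of $m$ is
$0.001-0.0003-0.00018>1/2000$. Therefore $m\le6000\,|K|$.
\end{proof}

Both tasks are now complete, and the main lemma follows.

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Compute clusters by Lemma~\ref{lem:partition}, and let $c\le n/10^5$
be the number of external edges. Each $G[X]$ has constant size, so
exhaustive search finds $\girth(G[X])$ and $\prune(G[X],K_X)$ in
constant time. Thus the value $g$ and the graph $G'$
of~\eqref{eq:def} are computed in $O(n)$ time. By
Lemma~\ref{lem:correct}, $\girth(G)=\min\{g,\girth(G')\}$. There are at
most $2c$ terminals in all, and adding an edge to a graph raises its
rank by at most one. So Lemma~\ref{lem:rank} gives
\[
\rank(G')\le c+\sum_X12000\,|K_X|\le24001\,c\le n/4.\qedhere
\]
\end{proof}

\section{Concluding remarks}
\label{sec:conclude}

The algorithm can return a minimum-weight cycle within the same time
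bound. It suffices to store the cycle behind the least recorded value,
and to remember which two edges each suppression replaced. The proof
allows loops and parallel edges, in which case the time is $O(|G|)$.
Running it on the dual graph therefore computes a minimum cut of a
weighted planar graph in deterministic linear time.

We have aimed at a short proof, and the hidden constant is enormous,
mainly because the cluster size may be squared in every phase of
Lemma~\ref{lem:partition}. A linear-time $r$-division with constant
$r$~\cite{Goodrich,KMS} would give far smaller clusters, at the price
of relying on heavier machinery. It would be interesting to find the
best constant in Lemma~\ref{lem:rank}, and to learn whether the
approach can be made practical.

\begin{thebibliography}{99}

\bibitem{AZ}
M.~Aigner and G.~M. Ziegler.
\newblock \emph{Proofs from THE BOOK}, chapter ``Probability makes
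counting (sometimes) easy''.
\newblock Springer, sixth edition, 2018.

\bibitem{BM}
J.~M. Boyer and W.~J. Myrvold.
\newblock On the cutting edge: simplified $O(n)$ planarity by edge
addition.
\newblock \emph{J. Graph Algorithms Appl.}, 8(3):241--273, 2004.

\bibitem{CFN}
P.~Chalermsook, J.~Fakcharoenphol, and D.~Nanongkai.
\newblock A deterministic near-linear time algorithm for finding
minimum cuts in planar graphs.
\newblock In \emph{Proc. SODA}, 2004.

\bibitem{CL}
H.-C. Chang and H.-I. Lu.
\newblock Computing the girth of a planar graph in linear time.
\newblock \emph{SIAM J. Comput.}, 42(3):1077--1094, 2013.
arXiv:1104.4892.

\bibitem{CHW}
A.~Czygrinow, M.~Ha\'n\'ckowiak, and W.~Wawrzyniak.
\newblock Fast distributed approximations in planar graphs.
\newblock In \emph{Proc. DISC}, 2008.

\bibitem{Djidjev}
H.~N. Djidjev.
\newblock A faster algorithm for computing the girth of planar and
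bounded genus graphs.
\newblock \emph{ACM Trans. Algorithms}, 7(1), 2010.

\bibitem{EGIS}
D.~Eppstein, Z.~Galil, G.~F. Italiano, and T.~H. Spencer.
\newblock Separator based sparsification I: planarity testing and
minimum spanning trees.
\newblock \emph{J. Comput. Syst. Sci.}, 52(1):3--27, 1996.

\bibitem{GH}
I.~Gholami and M.~Hajiaghayi.
\newblock Linear minimum cut and near-linear single-source shortest
paths.
\newblock arXiv:2611.34911, 2026. Also circulated as ``Linear
single-source shortest path and minimum cut, almost''.

\bibitem{Goodrich}
M.~T. Goodrich.
\newblock Planar separators and parallel polygon triangulation.
\newblock \emph{J. Comput. Syst. Sci.}, 51(3):374--389, 1995.

\bibitem{INSW}
G.~F. Italiano, Y.~Nussbaum, P.~Sankowski, and C.~Wulff-Nilsen.
\newblock Improved algorithms for min cut and max flow in undirected
planar graphs.
\newblock In \emph{Proc. STOC}, pages 313--322, 2011.

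\bibitem{Klein}
P.~N. Klein.
\newblock Multiple-source shortest paths in planar graphs.
\newblock In \emph{Proc. SODA}, 2005.

\bibitem{KMS}
P.~N. Klein, S.~Mozes, and C.~Sommer.
\newblock Structured recursive separator decompositions for planar
graphs in linear time.
\newblock In \emph{Proc. STOC}, 2013. arXiv:1208.2223.

\bibitem{KNZ}
R.~Krauthgamer, H.~L. Nguy$\tilde{\hat{\mbox{e}}}$n, and T.~Zondiner.
\newblock Preserving terminal distances using minors.
\newblock \emph{SIAM J. Discrete Math.}, 28(1):127--141, 2014.

\bibitem{LS}
J.~\L\k{a}cki and P.~Sankowski.
\newblock Min-cuts and shortest cycles in planar graphs in
$O(n\log\log n)$ time.
\newblock In \emph{Proc. ESA}, 2011. arXiv:1104.4890.

\bibitem{WY}
O.~Weimann and R.~Yuster.
\newblock Computing the girth of a planar graph in $O(n\log n)$ time.
\newblock \emph{SIAM J. Discrete Math.}, 24(2):609--616, 2010.

\end{thebibliography}
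\end{document}
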